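\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theorembodyfont{\rmfamily}
\newtheorem{definition}[equation]{Definition}
\newenvironment{pf}{\noindent\textbf{Proof.}}{\hfill$\square$\medskip}
\numberwithin{equation}{section}

\begin{document}
\def\P{\mathbb{P}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}
\def\O{\mathcal{O}}\def\Y{\mathcal{Y}}\def\D{\mathcal{D}}\def\K{\mathcal{K}}
\def\e{\varepsilon}\def\dar{\dashrightarrow}
\def\Br{\operatorname{Br}}\def\Pic{\operatorname{Pic}}\def\Gal{\operatorname{Gal}}
\def\vol{\operatorname{vol}}\def\Spec{\operatorname{Spec}}\def\Proj{\operatorname{Proj}}

\title{Ramified Fibrations and Rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}
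\maketitle

\begin{abstract}
We extend Sarkisov's rigidity theorem from conic bundles to all fibrations with rationally connected fibres. If such a fibration is non-split along a divisor which is large compared with the dimension, then every Mori fibre space birational to it lies over the same base. Hence the Brauer-Severi variety of every sufficiently ramified order, of any degree, is irrational and determines the centre of the order birationally. We then show that a quadric surface bundle with large discriminant over a rational base is rational exactly when it has a rational section. Finally, we write down stably rational, irrational complex varieties of every dimension at least three.
\end{abstract}

\section{Introduction}

Throughout, $k$ is a field of characteristic zero, not necessarily algebraically closed, and varieties are geometrically integral. A {\it Fano variety} is a normal projective variety with canonical singularities and ample anticanonical class. A dominant rational map is a {\it rationally connected fibration} if its generic fibre is birational to a smooth projective, geometrically rationally connected variety. It is a {\it Fano fibration} if its generic fibre is birational to a Fano variety.

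Quaternion orders and conic bundles are two descriptions of the same objects. Chan and Ingalls \cite{CI2} made this dictionary explicit with even Clifford algebras, and used it to attach Fano threefolds to the minimal del Pezzo quaternion orders. Those orders have small ramification. The other extreme is described by Sarkisov's theorem \cite{Sa}: if a standard conic bundle $X\to S$ has discriminant $\Delta$ with $|4K_S+\Delta|\neq\emptyset$, then $X$ determines the fibration birationally, and so is irrational. For complex threefolds, irrationality is now known as soon as $|2K_S+\Delta|\neq\emptyset$ \cite{CKPZ}.

Does large ramification have the same effect for orders of higher degree? Does it for quadric surface bundles, whose even Clifford algebras are again quaternion? What happens to a conic bundle after multiplying by $\P^m$? Degeneration gives stable irrationality for the {\it very general} member of many such families \cite{HKT,HPT,KT}, but it does not decide which members are rational. Pukhlikov's theorems on fibre spaces \cite{Pu} need birationally rigid fibres, and the fibres here are far from rigid. Quantum cohomology has recently dealt with one factor of $\P^1$ for cubic threefolds \cite{GX}.

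We answer the three questions together. Say that a fibration $X\dar S$ has {\it rigid base} if $k(S)\subset k(T)$ for every Fano fibration $X\dar T$. Then every Mori fibre space birational to $X$ lies over $S$. If $\dim S>0$, taking $T=\Spec k$ shows that $X$ is not birational to any Fano variety, so is irrational. Recall that a fibre of a regular proper model is {\it non-split} if it has no geometrically irreducible component of multiplicity one. Our main result, theorem~\ref{trigid}, gives for each $N$ a number $\e_N>0$ with the following property.

\begin{quote}\it
Let $X\dar S$ be a rationally connected fibration with $\dim X\le N$ and $S$ smooth projective. Suppose it is non-split at the generic points of a simple normal crossings divisor $\Delta$, and that $K_S+\e_N\Delta$ is pseudo-effective. Then it has rigid base.
\end{quote}

Nothing else is assumed about the fibres, and there is no generality hypothesis. For Fano fibrations the theorem also allows finer kinds of ramification. Here are the consequences when $S=\P^n$ and $\Delta$ is a smooth hypersurface of degree at least $(n+1)/\e_N$. All total spaces are to have dimension at most $N$.
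\begin{enumerate}
\item If $A$ is a maximal order of any degree ramified on $\Delta$, then $BS(A)\times\P^m$ is irrational. Among such orders, its function field determines $k(S)$ and the subgroup of $\Br k(S)$ generated by $A$.
\item A quadric surface bundle with discriminant $\Delta$ is rational if and only if it has a rational section. In particular the real threefolds $x^2+y^2+z^2=u\,p(u)$ of Colliot-Th\'el\`ene and Pirutka \cite{CTP} are irrational once $\deg p$ is large. Benoist and Pirutka \cite{BP} left their rationality over $\R$ open for every $p$.
\item A fibration in del Pezzo surfaces of degree at most four and Picard rank one is irrational if the monodromy on its lines ramifies along $\Delta$. The same argument gives stably rational, irrational complex varieties in each dimension $\ge3$. The examples of \cite{BCSS} are threefolds.
\end{enumerate}
We do not compute $\e_N$, and for conic bundles themselves the results quoted above have better constants. Also $\e_N$ must tend to zero with $N$, so we do not prove stable irrationality.

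A single Mori fibre space birational to $X$ need not see the ramification, which can hide in its base. We therefore work with whole towers of fibrations, and pass the ramification down the tower as a boundary. We show that all towers whose steps are suitably bounded end at the same field.

Several ideas are borrowed. The use of ramification as a boundary on all birational models comes from the Mori program for orders \cite{CI1,Cetal}. We connect fibrations by walking along the pseudo-effective cone, as in Hacon-McKernan \cite{HM} and Shokurov-Choi \cite{SC}. The bounds come from Birkar's theorem \cite{B2}. Boundedness has been combined with the Sarkisov program before for threefolds, see \cite{SC,PS}. The final induction is that of Newman's diamond lemma \cite{Ne}.

The paper is arranged as follows. In \S\ref{sdata} we isolate the one property of ramification that we need. In \S\ref{sadj} we prove a weak form of the Sarkisov program over $k$, and in \S\ref{sbound} we bound the fibrations which occur in it. The main theorem is proved in \S\ref{score}. The three applications occupy \S\ref{sbs}, \S\ref{squad} and \S\ref{sdp}.

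\section{Ramification Data}\label{sdata}

In this section we fix a variety $X$ over $k$ and record ramification on all of its rationally connected fibrations at once.

A {\it quotient} of $X$ is a field $k\subset F\subset k(X)$ which is the function field of the base of a rationally connected fibration on $X$. We allow $F=k(X)$. If $E\subset F$ are quotients, then $F$ is the function field of a rationally connected variety over $E$. Conversely, if $F$ is a quotient and $F/E$ is such an extension with $k\subset E$, then $E$ is a quotient by \cite{GHS}.

A {\it place} of $F$ is the valuation $v$ of a prime divisor on a normal $k$-variety with function field $F$. We write $\O_v$ and $\kappa(v)$ for its ring and residue field. Prime divisors on normal models of $F$ over $E$, or over the ring of a place of $E$, are also places of $F$. We abbreviate simple normal crossings to snc. A divisor is {\it relatively snc} if its components and all their intersections are smooth over the base and of the expected codimension.

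\begin{definition}\label{ddatum}
A {\it ramification datum} on $X$ is a choice, for each quotient $F$, of a set of places of $F$, called {\it bad}, subject to two conditions.
\begin{enumerate}
\item No place of $k(X)$ is bad.
\item Let $E\subset F$ be quotients and $v$ a place of $E$. Suppose $F$ has a smooth projective model $\Y$ over $\O_v$, with a relatively snc divisor $\D$ which contains every bad prime divisor of $\Y$. Then $v$ is not bad.
\end{enumerate}
\end{definition}

Apply 2) with $F=k(X)$ and use generic smoothness. We see that a normal model $Y$ of any quotient carries only finitely many bad prime divisors. We write $R_Y$ for their sum.

\begin{definition}
A place $v$ of a quotient is {\it split} if it extends to a place $u$ of $k(X)$ with ramification index one, such that $\kappa(v)$ is algebraically closed in $\kappa(u)$.
\end{definition}

This is Skorobogatov's notion \cite{Sk}. It is equivalent to the condition on the fibre of a regular proper model recalled in the introduction.

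\begin{lemma}\label{lsplit}
The non-split places form a ramification datum. Given a quotient $K$, we get another datum by calling a place of $F$ bad when $F\supset K$ and the place is non-split and non-trivial on $K$.
\end{lemma}
\begin{pf}
Condition 1) is clear. In 2), the closed fibre of $\Y$ is smooth and geometrically connected. It defines a place $w$ of $F$ of index one over $v$, and $\kappa(v)$ is algebraically closed in $\kappa(w)$. So if $w$ is split, then $v$ is split. The closed fibre is not in $\D$, so $w$ is not bad, and the first claim follows. For the second we may assume that $E\supset K$ and $v$ is non-trivial on $K$. Then the same holds for $F$ and $w$, so $w$ is again split.
\end{pf}

We will need two facts on residues of Brauer classes. A general reference is \cite{CTS}.

\begin{lemma}\label{lres}
\begin{enumerate}
\item Let $F'$ be a finite extension of a quotient $F$, and let $\alpha\in\Br F'$ die in $k(X)\otimes_FF'$. Let $v'$ be a place of $F'$ which is unramified over a split place $v$ of $F$. Then $\alpha$ is unramified at $v'$.
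\item Let $\Y$ be smooth over $\O_v$ and let $\D$ be relatively snc. Let $\alpha$ be a Brauer class on the function field which is unramified outside $\D$. Then the residue of $\alpha$ along a component $D$ of $\D$ is unramified at the generic points of the closed fibre of $D$.
\end{enumerate}
\end{lemma}
\begin{pf}
For 1), let $u$ be as in the definition of split. Then $u$ and $v'$ have a common extension of index one over $v'$, with residue field $\kappa(u)\otimes_{\kappa(v)}\kappa(v')$. The residue of $\alpha$ in $H^1(\kappa(v'),\Q/\Z)$ dies in this field. As $\kappa(v')$ is algebraically closed in it, the residue is zero.

For 2), such a generic point has codimension two in $\Y$ and lies on no other component of $\D$. The secondary residues of $\alpha$ at a point of codimension two sum to zero \cite[\S1]{Ka}, and here the sum has only one term.
\end{pf}

\section{Adjoint Divisors}\label{sadj}

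We now connect two fibrations by a chain of contractions of varieties of Fano type. We use only models which are the $\Proj$ of a section ring, so that everything is defined over the ground field.

A {\it contraction} is a morphism $g:Y\to T$ of normal projective varieties with $g_*\O_Y=\O_T$. A {\it birational contraction} $W\dar V$ is a birational map whose inverse contracts no divisor. It is {\it $L$-nonpositive} if, on a common resolution, the pull back of $L$ exceeds that of its transform by an effective divisor exceptional over $V$. If a multiple of a $\Q$-divisor $L$ is effective, we write $I(L)$ for the field of ratios of sections of the multiples of $L$.

\begin{definition}
An {\it admissible pair} over a field $E$ consists of a normal projective variety $Y$ and a big effective $\Q$-divisor $B$, such that $K_Y+B\sim_\Q0$ and all log discrepancies of $(Y,B)$ are at least $\frac12$.
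\end{definition}

Such a $Y$ is of Fano type, hence rationally connected \cite{Zh}. The general geometric fibre of a contraction of $Y$, with the restriction of $B$, is again admissible. A Fano variety is admissible if we take $mB$ to be a general member of $|-mK_Y|$ with $m$ large and divisible.

The following is \cite[Corollary 1.1.5]{BCHM} together with the base point free theorem.

\begin{theorem}\label{tbchm}
Let $W$ be smooth projective over an algebraically closed field and let $A$ be a general ample $\Q$-divisor. Let $B$ range over a rational polytope of effective divisors with $(W,A+B)$ klt. The $B$ for which $K_W+A+B$ is pseudo-effective form a finite union of rational polytopes. For each of these, there is one birational contraction $W\dar V$ which, for all rational $B$ in the polytope, is $(K_W+A+B)$-nonpositive and makes this divisor semiample.
\end{theorem}

Now let $W$ be smooth projective over $k$, let $R$ be a reduced snc divisor, and let $0<\e\le\frac12$ be rational. Assume that $K_W+\e R$ is not pseudo-effective. Let $A_1,A_2$ be big semiample divisors. For $p=(x,y)\in\R^2_{\ge0}$ put
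$$L_p=K_W+\e R+xA_1+yA_2,$$
and let $\Gamma$ be the set of $p$ for which $L_p$ is pseudo-effective but not big.

\begin{proposition}\label{ppath}
The set $\Gamma$ is a polygonal path from one axis to the other, and it meets each axis once. It can be cut into finitely many segments with rational endpoints so that the following holds. If $p$ is an endpoint and $r$ is the midpoint of a segment, then there is an admissible pair $(Y,B)$ of positive dimension over $I(L_p)$, with function field $k(W)$, such that
\begin{enumerate}
\item every prime divisor of $Y$ is a divisor on $W$, and $B$ is at least $\e$ times the transform of $R$;
\item $I(L_r)$ is the function field of the target of a contraction $Y\to T$ over $I(L_p)$.
\end{enumerate}
\end{proposition}
\begin{pf}
The set $P$ of those $p$ with $L_p$ pseudo-effective is closed and convex, and it misses the origin. Since the $A_i$ are big, $L_p$ is big when $x+y\gg0$, and $L_{tp}$ is big for $p\in P$ and $t>1$. So each ray from the origin meets $\Gamma$ once, at its first point in $P$. Choose rational numbers $0<\delta<C$ with $\delta<x+y<C$ on $\Gamma$, and let $P'=P\cap\{x+y\le C\}$.

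As the $A_i$ are big and semiample, we can write $A_i\sim_\Q A+B_i$, with $A$ a general ample $\Q$-divisor and $B_i\geq0$, so that $(W,\e R+C(A+B_1+B_2))$ is klt. Theorem~\ref{tbchm} now applies over $\bar k$, with fixed ample part of class $\delta A$. It covers $P'$ by finitely many rational polygons. The two-dimensional ones suffice, because $P'$ is convex with non-empty interior. In particular $P'$ is a rational polygon and $\Gamma$ is a polygonal path in its boundary. Cut $\Gamma$ into rational segments $[p,q]$, each lying in one of the two-dimensional polygons $Q$.

Let $V_0$ be the model for $Q$ and let $u$ be a rational interior point of $Q$. Then $L_u$ is big, so it defines a birational morphism $V_0\to V$. On a contracted curve, the degree of $L_s$ is a non-negative affine function of $s\in Q$ which vanishes at $u$. So it vanishes identically. Hence for rational $s\in Q$ the semiample fibration of $L_s$ factors through $V$, and $W\dar V$ is $L_s$-nonpositive.

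Now $V$ is the $\Proj$ of the section ring of $L_u$. Therefore $V$, the map $W\dar V$ and the contractions $V\to T_s$ given by the $L_s$ are all defined over $k$. We have $k(T_s)=I(L_s)$. Since $2L_r=L_p+L_q$, the map $V\to T_p$ factors through $T_r$.

Write $p=(x,y)$. Let $m\Theta$ be a general member of $|m(xA_1+yA_2)|$, with $m\ge2$ sufficiently divisible. Then $\e R+\Theta$ is snc with coefficients at most $\frac12$, so its log discrepancies are at least $\frac12$. By nonpositivity the same is true of its transform $B_V$ on $V$. Also $B_V$ is big, and $K_V+B_V$ is pulled back from $T_p$. Take $(Y,B)$ to be the generic fibre of $(V,B_V)\to T_p$, and $T$ to be that of $T_r\to T_p$. As $L_p$ is not big, $\dim Y>0$.
\end{pf}

\section{Boundedness}\label{sbound}

In this section we fix a ramification datum on $X$ and bound the extensions $I(L_r)/I(L_p)$ together with their bad divisors. No constant will depend on $k$, on $X$ or on the datum.

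\begin{definition}
An extension of quotients $F/E$ has {\it size at most $d$} if it has a smooth projective model $Y\subset\P^d_E$ such that $R_Y$ is snc and both $Y$ and $R_Y$ have degree at most $d$.
\end{definition}

We use noetherian induction in the following form. Reduced equidimensional subschemes of $\P^d$ of bounded degree, over all fields of characteristic zero, are points of a Hilbert scheme of finite type over $\Q$. Take the closure of the set of points under consideration. Suppose a construction at its generic points always spreads out to a dense open subset. Repeating this on the complement, we see that the construction can be made with bounded degrees at every point. Degrees of graphs are measured in the Segre embedding.

\begin{lemma}\label{lpush}
For each $d$ there is a $d'$ with the following property. Let $E\subset G\subset F$ be quotients. Suppose $F/E$ has a normal projective model $Y\subset\P^d_E$ and $G/E$ has a projective model $T\subset\P^d_E$. If $Y$, $R_Y$ and the graph of $Y\dar T$ have degree at most $d$, then $G/E$ has size at most $d'$.
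\end{lemma}
\begin{pf}
Over any field of characteristic zero we can choose projective resolutions $Y'\to Y$ and $T'\to T$, with a morphism $g:Y'\to T'$, and snc divisors $D\subset Y'$ and $D'\subset T'$, as follows. The divisor $D$ contains the exceptional locus and the preimage of $R_Y$. Over $T'-D'$, the map $g$ is smooth and $D$ is relatively snc. To do this, resolve, apply generic smoothness, and then blow up over the complement of the good open set.

These choices spread out. By noetherian induction, $T'$ and $D'$ can be taken of bounded degree in a projective space of bounded dimension. Every bad prime divisor of $Y'$ lies in $D$. So condition 2) of definition~\ref{ddatum} gives $R_{T'}\le D'$.
\end{pf}

\begin{lemma}\label{ladj}
For each $d$ there are a rational number $0<\e(d)\le\frac12$ and an integer $d'$ with the following property. Let $Y\subset\P^d_E$ be a smooth projective rationally connected variety of positive dimension, with hyperplane class $H$. Let $R$ be a reduced snc divisor on it. Suppose $Y$ and $R$ have degree at most $d$.
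\begin{enumerate}
\item $K_Y+\e(d)R$ is not pseudo-effective.
\item The least $c$ for which $L=K_Y+\e(d)R+cH$ is pseudo-effective is rational, and a multiple of $L$ is effective. The field $I(L)$ is the function field of the image of a map $Y\dar\P^{d'}_E$ whose graph has degree at most $d'$.
\end{enumerate}
\end{lemma}
\begin{pf}
Rational connectedness is open and closed in smooth projective families, and a free rational curve on the geometric generic fibre spreads out. So $Y_{\bar E}$ has a free rational curve $C$ of degree at most some $e=e(d)$. We have $K_Y\cdot C\le-2$. Also $R\cdot C\le de$, since $dH-R$ is linearly equivalent to an effective divisor. So 1) holds with $\e(d)=1/(2de)$.

For 2), apply theorem~\ref{tbchm} on the geometric generic fibre of a family of such pairs. There $c$ is rational. Moreover there are birational morphisms $\mu:Y'\to Y$ and $\nu:Y'\to V$ of normal varieties, a contraction $g:V\to T$ with $\dim T<\dim Y$, and an $m>0$ with $mL$ integral, such that
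$$\mu^*(mL)\sim\nu^*g^*A+Z.$$
Here $A$ is very ample, and $Z$ is effective and $\nu$-exceptional. All this persists on the geometric fibres over a dense open set. On these fibres $mL$ is effective and not big, so $c$ is still the threshold. The system $|mL|$ generates $I(L)$, and its dimension and the degree of its graph are bounded. As $mL$ is defined over $E$, noetherian induction finishes the proof.
\end{pf}

The main input is Birkar's theorem \cite[Corollary 1.2]{B2}.

\begin{theorem}\label{tbab}
The complex varieties $Y$ which occur in admissible pairs $(Y,B)$ of a given dimension form a bounded family.
\end{theorem}

\begin{lemma}\label{lample}
For each $n$ there is a $b$ such that every admissible pair $(Y,B)$ of dimension at most $n$, over any field $E$ of characteristic zero, has $\vol(-K_Y)\le b$ and carries a very ample Cartier divisor $H$ with $-bK_Y-H$ big.
\end{lemma}
\begin{pf}
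We may assume $\dim Y=n>0$. First let $E$ be algebraically closed. By the Lefschetz principle, theorem~\ref{tbab} gives a very ample $H_0$ with $H_0^n$ bounded. The ample model $Y'$ of $-K_Y$ exists by \cite{BCHM}, applied to a small $\Q$-factorialization. The birational contraction $Y\dar Y'$ is crepant for $K_Y+B$. So $Y'$ is $\frac12$-lc with $-K_{Y'}$ ample. Such varieties are bounded and their canonical classes have bounded Cartier index \cite{B1,B2}. Hence $\vol(-K_Y)=(-K_{Y'})^n$ takes finitely many positive values.

The ramification divisor of a finite projection to $\P^n$ shows that $K_Y+(n+1)H_0$ is effective. Restricting $l$ times to a general $Z\in|H_0|$, we get
$$h^0(l(-aK_Y-H_0))\ \ge\ h^0(-laK_Y)-l\,h^0(Z,la(n+1)H_0|_Z).$$
Letting $l\to\infty$ gives
$$\vol(-aK_Y-H_0)\ \ge\ a^n\vol(-K_Y)-n\,(a(n+1))^{n-1}H_0^n.$$
So $-aK_Y-H_0$ is big for some bounded $a$.

Now let $E$ be arbitrary. Over $\C$, Kawamata-Viehweg vanishing gives $\Pic Y=H^2(Y,\Z)$. By boundedness, $\Pic Y_{\bar E}$ is therefore one of finitely many finitely generated groups. Finite groups of automorphisms of these have bounded order, by Minkowski's theorem. So the class of $H_0$ has a bounded number of Galois conjugates. Their sum $H_1$ is very ample, and $-a_1K_Y-H_1$ is big for a bounded $a_1$. Thus $H_1^n$ is bounded, and so is $h=h^0(H_1)\le H_1^n+n$. As the class $H_1$ is invariant, it embeds $Y$ over $E$ in a Brauer-Severi variety of dimension $h-1$. The anticanonical class of that variety restricts to $H=hH_1$, which is the required divisor.
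\end{pf}

\begin{proposition}\label{pcontr}
For each $n$ and $\e>0$ there is a $d'$ with the following property. Let $F$ be a quotient and $k\subset E\subset F$. Let $(Y,B)$ be an admissible pair over $E$ of dimension at most $n$, with function field $F$ and $B\ge\e R_Y$. Let $g:Y\to T$ be a contraction. Then $E$ and $E(T)$ are quotients, and $E(T)/E$ has size at most $d'$.
\end{proposition}
\begin{pf}
Both $Y$ and the general fibres of $g$ are rationally connected, so the two fields are quotients. We may assume $\dim Y=n$. Take $b$ and $H$ from lemma~\ref{lample}. Then $H^n\le b^{n+1}$, so $|H|$ embeds $Y$ with bounded degree in a projective space of bounded dimension. The degree of $R_Y$ is bounded too, since
$$\e R_Y\cdot H^{n-1}\le-K_Y\cdot H^{n-1}\le(n+1)H^n.$$

Let $Y_t$ be a general geometric fibre of $g$, of dimension $r$. It is admissible and $-bK_{Y_t}-H|_{Y_t}$ is big. So its degree is at most $b^r\vol(-K_{Y_t})\le b^{r+1}$, and its Hilbert polynomial lies in a fixed finite set.

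The map $t\mapsto[Y_t]$ to the Hilbert scheme of $Y$ is defined over $E$, and is injective on a dense open subset of $T$. By generic flatness $Y_t$ has trivial normal sheaf. So the tangent space to the Hilbert scheme at $[Y_t]$ has dimension $\dim T$. It follows that $T$ maps birationally onto an irreducible component $T'$ of the Hilbert scheme, and that the graph of $Y\dar T'$ is a component of the universal family. As $Y$ varies, these Hilbert schemes and universal families are fibres of fixed projective morphisms of finite type $\Q$-schemes. So their components have bounded degree, and lemma~\ref{lpush} applies.
\end{pf}

\section{The Core and Rigidity}\label{score}

We now show that all towers of bounded fibrations end at the same place, provided the bound is allowed to grow as the dimension drops. Fix $N\geq1$ and define integers $d_N\le d_{N-1}\le\dots\le d_0$ as follows.

Let $d_N$ be the constant of proposition~\ref{pcontr} for $n=N$ and $\e=\frac12$. Given $d_n$, choose $d_{n-1}\ge d_n$ at least as large as
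\begin{enumerate}
\item[(a)] the constant of proposition~\ref{pcontr} for $n$ and $\e(d_n)$, and
\item[(b)] the constant of lemma~\ref{lpush} for $\max(d_n,d')$, where $d'$ is given by lemma~\ref{ladj} for $d_n$.
\end{enumerate}

Let $X$ be a variety of dimension at most $N$ with a ramification datum. For quotients $E\subsetneq F$, write $F\to E$ if $F/E$ has size at most $d_n$, where $n$ is the transcendence degree of $F$ over $k$. Each arrow lowers the transcendence degree.

\begin{theorem}\label{tcore}
All maximal chains $F\to F_1\to F_2\to\cdots$ which start at a given quotient $F$ end at the same quotient. We call it the {\rm core} of $F$.
\end{theorem}
\begin{pf}
We use induction on the transcendence degree $n$ of $F$, the case $n=0$ being trivial. Suppose $E\subset G$ are quotients of transcendence degree less than $n$, and $G/E$ has size at most $d_{n-1}$. Then $G=E$ or $G\to E$, so $G$ and $E$ have the same core. We use this observation twice below.

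Suppose $F\to E_1$ and $F\to E_2$. We must show that $E_1$ and $E_2$ have the same core. Put $d=d_n$ and $\e=\e(d)$, and let $Y_i\subset\P^d_{E_i}$ be models as in the definition of size. Lemma~\ref{ladj} gives thresholds $c_i>0$ and fields
$$G_i=I(K_{Y_i}+\e R_{Y_i}+c_iH),\qquad E_i\subset G_i\subset F.$$

We first realize $G_1$ and $G_2$ on one model. Let $T_i$ be a projective model of $E_i$ over $k$, and let $\Y_i\subset\P^d\times T_i$ be the closure of $Y_i$. Choose a smooth projective model $W$ of $F$ which dominates both $\Y_i$ and has $R_W$ snc. This is possible, since the bad divisors on a log resolution are either exceptional or transforms of bad divisors.

The generic fibre $W_i$ of $W\to T_i$ has a birational morphism $\mu_i$ to $Y_i$. The pair $(Y_i,\e R_{Y_i})$ is canonical, being snc with coefficients at most $\frac12$. Hence
\begin{equation}\label{ecan}
(K_W+\e R_W)|_{W_i}=\mu_i^*(K_{Y_i}+\e R_{Y_i})+(\text{effective exceptional}).
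\end{equation}
By lemma~\ref{ladj}, $K_W+\e R_W$ is not pseudo-effective.

Let $H_i$ and $M_i$ be the pull backs to $W$ of the hyperplane class of $\P^d$ and of a very ample class on $T_i$. For $l>0$ the divisor $A_i=H_i+lM_i$ is big and semiample. We claim that for $l\gg0$,
\begin{equation}\label{eiitaka}
I(K_W+\e R_W+c_iA_i)=G_i .
\end{equation}
Restriction to $W_i$ and (\ref{ecan}) give the inclusion $\subset$. For the other, fix $m$ so that the ratios of sections of $m(K_{Y_i}+\e R_{Y_i}+c_iH)$ generate $G_i$ over $E_i$. Push $m(K_W+\e R_W+c_iH_i)$ forward to $T_i$ and apply Serre's theorem. For $l\gg0$, the sections of $m(K_W+\e R_W+c_iA_i)$ span those on $W_i$, and their ratios include generators of $E_i$. This proves (\ref{eiitaka}).

The divisor in (\ref{eiitaka}) has an effective multiple, and it is not big on $W_i$. So $(c_1,0)$ and $(0,c_2)$ are the two ends of the path $\Gamma$ of proposition~\ref{ppath}, applied with $R=R_W$.

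Let $p$ be an endpoint and $r$ the midpoint of one of its segments, and let $(Y,B)$ be the resulting admissible pair. Every prime divisor of $Y$ appears on $W$, so $B\ge\e R_Y$. By proposition~\ref{pcontr} and (a), $I(L_r)/I(L_p)$ is an extension of quotients of size at most $d_{n-1}$. Both fields have transcendence degree less than $n$, because $L_r$ is not big. So they have the same core. Moving along $\Gamma$, we find that $G_1$ and $G_2$ are quotients of transcendence degree less than $n$ with the same core.

Finally, $G_i/E_i$ has size at most $d_{n-1}$ by lemma~\ref{ladj}, lemma~\ref{lpush} and (b). So $E_i$ has the same core as $G_i$, and we are done.
\end{pf}

Put $\e_N=\e(d_0)$. It depends only on $N$.

\begin{definition}
A reduced divisor $\Delta$ on a smooth projective variety $S$ is {\it $N$-large} if, for some $0\le\lambda\le\e_N$, the pair $(S,\lambda\Delta)$ is canonical and $K_S+\lambda\Delta$ is pseudo-effective.
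\end{definition}

An snc divisor with $K_S+\e_N\Delta$ pseudo-effective is $N$-large. So is a reduced hypersurface in $\P^n$ of degree $e\ge(n+1)/\e_N$ whose multiplicities are at most $e/(n+1)$. Indeed we may take $\lambda=(n+1)/e$, since an effective $\Q$-divisor on a smooth variety with all multiplicities at most one gives a canonical pair. On $\P^1$ the only condition is $e\ge2/\e_N$.

\begin{theorem}\label{trigid}
Let $\pi:X\dar S$ be a rationally connected fibration with $\dim X\le N$, and let $\Delta\subset S$ be $N$-large. Suppose one of the following holds.
\begin{enumerate}
\item Every component of $\Delta$ is non-split.
\item $\pi$ is a Fano fibration, and there is a ramification datum on $X$ for which every component of $\Delta$ is bad.
\end{enumerate}
Then $k(S)\subset k(T)$ for every Fano fibration $X\dar T$. In particular, if $\dim S>0$ then $X$ is not birational to a Fano variety and is not rational.
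\end{theorem}
\begin{pf}
Put $K=k(S)$. In case 1) we use the second datum of lemma~\ref{lsplit}, so in both cases the components of $\Delta$ are bad.

Apply proposition~\ref{pcontr} with $g$ the identity. By the choice of $d_N$, we have $F\to E$ whenever the quotient $F$ is the function field of an admissible pair $(Y,B)$ of positive dimension over $E$ with $R_Y=0$. As $k(X)$ has no bad places, every Fano fibration $X\dar T$ satisfies $k(X)\to k(T)$ or $k(X)=k(T)$. So $k(T)$ contains the core of $k(X)$, by theorem~\ref{tcore}. It remains to see that this core is $K$.

First we find a chain from $k(X)$ to $K$. In case 2) we have just done so. In case 1), let $F\supsetneq K$ be any quotient. A smooth projective model of $F/K$ is rationally connected, so its canonical class is not pseudo-effective. Apply proposition~\ref{ppath} to it over the ground field $K$, with $R=0$ and $A_1=A_2$ ample. We obtain a field $K\subset E\subsetneq F$ and an admissible pair $(Y,B)$ over $E$ with function field $F$. The prime divisors of $Y$ are trivial on $K$, so $R_Y=0$. Thus $F\to E$. Starting at $k(X)$ and repeating, we reach $K$.

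Secondly, the chain stops at $K$. Suppose $K\to E$, and let $Y$ be a model of $K/E$ showing that its size is at most $d_0$. Choose a smooth projective model $W$ of $K$ which dominates $S$, and which maps to a model of $E$ with generic fibre dominating $Y$. Let $\widetilde\Delta$ be the transform of $\Delta$ on $W$. As $(S,\lambda\Delta)$ is canonical, $K_W+\lambda\widetilde\Delta$ is pseudo-effective. Hence so is $K_W+\e_NR_W$. Restricting to the generic fibre and pushing forward, we find that $K_Y+\e_NR_Y$ is pseudo-effective. This contradicts lemma~\ref{ladj}.
\end{pf}

\textbf{Remark:} The constant must depend on $N$. Let $a\in k$ be a non-square and let $\theta_1,\dots,\theta_n\in k$ be distinct, with $n\geq3$. Eliminating $s,t$ from
$$x_i^2-ay_i^2=s-\theta_it,\qquad i=1,\dots,n,$$
gives an intersection $X\subset\P^{2n-1}$ of $n-2$ quadrics, of dimension $n+1$, with $-K_X=\O(4)$. Its affine cone is normal, Gorenstein and flat over the $(s,t)$-plane. Pull the cone back to the blow up of this plane at the origin. The result has Gorenstein toric singularities over $\bar k$ and effective relative canonical divisor. So $X$ has canonical singularities and is Fano. The fibration $s/t$ is rationally connected. It is non-split at every $\theta_i$ by lemma~\ref{lres}, applied to the quaternion algebras $(a,(s-\theta_it)/(s-\theta_jt))$. Hence $\e_{n+1}<2/n$.

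\section{Brauer-Severi Varieties of Orders}\label{sbs}

In this section $S$ is a smooth projective variety of positive dimension and $A$ is a maximal order on $S$, of any degree. Its ramification divisor is the sum of the prime divisors along which its class $[A]\in\Br k(S)$ has non-zero residue. We write $BS(A)$ for the component of the Brauer-Severi scheme which dominates $S$.

\begin{theorem}\label{tbs}
Suppose the ramification divisor of $A$ contains an $N$-large divisor, and let $\dim BS(A)+m\le N$.
\begin{enumerate}
\item The fibration $BS(A)\times\P^m\to S$ has rigid base. In particular $BS(A)\times\P^m$ is irrational.
\item Let $S',A',m'$ satisfy the same hypotheses. Then every birational map
$$BS(A)\times\P^m\dar BS(A')\times\P^{m'}$$
over $k$ lies over a birational map $S\dar S'$, under which $[A]$ and $[A']$ generate the same subgroup of the Brauer group.
\end{enumerate}
\end{theorem}
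\begin{pf}
The class $[A]$ dies on $X=BS(A)\times\P^m$. By lemma~\ref{lres}, every component of the ramification divisor is non-split, so theorem~\ref{trigid} gives 1). In 2), both maps to the base are Fano fibrations with rigid base. Hence each of $k(S)$ and $k(S')$ contains the other inside $k(X)$. By Amitsur's theorem \cite{Am}, each of $[A]$ and $[A']$ generates the kernel of $\Br k(S)\to\Br k(X)$.
\end{pf}

For quaternion orders the subgroup determines the generic conic, so we obtain a cancellation theorem.

\begin{corollary}
Let $X\to S$ and $X'\to S'$ be standard conic bundles with $N$-large discriminants. If $X\times\P^m$ and $X'\times\P^m$ are birational and have dimension at most $N$, then $X$ and $X'$ are birational as conic bundles.
\end{corollary}

\textbf{Remark:} Every connected cyclic \'etale cover of degree $r$ of a smooth complex plane curve is the ramification of a maximal order of degree $r$ on $\P^2$ \cite{AM,dJ}. For fixed $r\geq2$, theorem~\ref{tbs} applies to all of these orders once the curve has degree at least $3/\e_{r+1}$.

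\section{Quadric Surface Bundles}\label{squad}

A quadric cone is geometrically integral, so a quadric surface bundle with simple degeneration is split along its discriminant. In this section we detect the discriminant by a finer datum. It records the fields of definition of the Brauer classes which die on $X$.

For a quotient $F$ of $X$ and a finite extension $F'/F$, put
$$\K(F'/F)=\ker\big(\Br F'\to\Br(k(X)\otimes_FF')\big).$$

\begin{definition}
A place $v$ of $F$ is {\it Brauer good} if it is split and, for every finite extension $F'/F$, the map $\K(F_0/F)\to\K(F'/F)$ is surjective. Here $F_0$ is the largest subextension of $F'/F$ which is unramified at all places over $v$.
\end{definition}

\begin{proposition}\label{pbrauer}
The places which are not Brauer good form a ramification datum.
\end{proposition}
\begin{pf}
Condition 1) is clear. Let $E\subset F$, $v$, $\Y$ and $\D$ be as in condition 2). Let $Y$ be the generic fibre of $\Y$ and $w$ the place of its closed fibre. Then $w$ is Brauer good, so $v$ is split as in lemma~\ref{lsplit}.

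Let $E'/E$ be finite and $\xi\in\K(E'/E)$. Let $E^{ur}$ be the largest algebraic extension of $E$ unramified over $v$, and put $E_0=E'\cap E^{ur}$. As $E^{ur}/E$ is Galois, $E'$ and $E^{ur}$ are linearly disjoint over $E_0$. We must lift $\xi$ to $\K(E_0/E)$.

The subextensions of $E'(Y)/F$ are the fields $E''(Y)$ with $E\subset E''\subset E'$. Since $\Y$ is smooth, such a field is unramified over $w$ exactly when $E''$ is unramified over $v$. As $w$ is Brauer good, there is therefore a class $\eta\in\K(E_0(Y)/F)$ which equals $\xi$ in $\Br E'(Y)$.

We claim that $\eta\in\Br Y_{E_0}$. Pull $(\Y,\D)$ back to the integral closure of $\O_v$ in $E_0$, obtaining a finite \'etale cover $(\Y_0,\D_0)$. Prime divisors of $\Y$ outside $\D$ are split. So $\eta$ is unramified outside $\D_0$, by part 1) of lemma~\ref{lres}.

Let $D$ be a component of $\D_0$, and let $C$ be the algebraic closure of $E_0$ in its function field. Since $D$ is smooth and proper over $\O_v$, we have $C\subset E^{ur}$. Hence $C\otimes_{E_0}E'$ is a field $CE'$, and $CE'\cap E^{ur}=C$. Over $E'$ the class $\eta$ becomes constant, so its residue along $D$ is killed by $CE'$. The cyclic extension defined by this residue is thus induced by a constant extension $C'$ with $C\subset C'\subset CE'$. By part 2) of lemma~\ref{lres} it is unramified along the whole closed fibre of $D$, so $C'\subset E^{ur}$. Hence $C'=C$ and the residue is zero. Purity for the Brauer group now gives the claim.

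Let $M=\Pic Y_{\bar E}$. As $Y$ is rationally connected, $M$ is free of finite rank and embeds in $H^2(Y_{\bar E},\Z_\ell(1))$. By smooth and proper base change, the Galois action on $M$ factors through $\Gal(E^{ur}/E)$. The absolute Galois groups of $E_0$ and $E'$ have the same image in this group. So $H^i(E_0,M)\to H^i(E',M)$ is bijective for $i=0,1$. We now compare the Hochschild-Serre sequence
\begin{equation}\label{ehs}
H^0(E_0,M)\to\Br E_0\to\ker(\Br Y_{E_0}\to\Br Y_{\bar E})\to H^1(E_0,M)
\end{equation}
with the one for $E'$.

Over $E'$ we have $\eta=\xi$. So $\eta$ lies in the third term of (\ref{ehs}), and its image in $H^1(E_0,M)$ vanishes. Thus $\eta$ comes from some $\xi_1\in\Br E_0$. The class $\xi-\xi_1$ dies on $Y_{E'}$, so it comes from $H^0(E',M)=H^0(E_0,M)$. It is therefore the restriction of a class $\xi_2\in\Br E_0$ which dies on $Y_{E_0}$. Now $\xi_1+\xi_2$ restricts to $\xi$. It pulls back to $\eta$, so it lies in $\K(E_0/E)$.
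\end{pf}

Let $q$ be a non-degenerate quadratic form of rank four over a field $K$, with $\det q$ not a square. Recall that $Cl_0(q)$ is a quaternion algebra over $L=K(\sqrt{\det q})$. The quadric $q=0$ is the Weil restriction of the conic of this algebra, so $q$ is isotropic exactly when $Cl_0(q)$ is split \cite[\S15]{KMRT}.

\begin{theorem}\label{tquad}
Let $\pi:X\dar S$ have as generic fibre a smooth quadric surface $q=0$. Suppose $\det q$ has odd valuation along every component of a non-zero $N$-large divisor $\Delta$, and let $\dim X+m\le N$. If $\pi$ has no rational section, then $X\times\P^m\dar S$ has rigid base. Consequently, when $S$ is rational the following are equivalent.
\begin{enumerate}
\item $X$ is rational.
\item $X\times\P^m$ is birational to a Fano variety.
\item $\pi$ has a rational section.
\item The quaternion algebra $Cl_0(q)$ is split.
\end{enumerate}
\end{theorem}
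\begin{pf}
Put $K=k(S)$ and use the datum of proposition~\ref{pbrauer} on $X\times\P^m$. Suppose $q$ is anisotropic. Then $Cl_0(q)$ gives a non-zero element of $\K(L/K)$, since $q$ becomes isotropic over $k(X)$.

On the other hand, the Galois group of $K$ exchanges the two rulings. So every invariant divisor class on the quadric is a multiple of the hyperplane class, and is defined over $K$. The Hochschild-Serre sequence then gives $\K(K/K)=0$.

Each component of $\Delta$ ramifies in $L$, so it is not Brauer good. The product of a quadric and $\P^m$ is Fano, so case 2) of theorem~\ref{trigid} applies. This proves the first assertion, and with it 2) $\Rightarrow$ 3). The implications 3) $\Rightarrow$ 1) $\Rightarrow$ 2) are clear, and 3) $\Leftrightarrow$ 4) was recalled above.
\end{pf}

\begin{corollary}
Let $P\in\R[u]$ be squarefree of degree at least $2/\e_3$, and suppose $P$ takes a negative value. Then the threefold $x^2+y^2+z^2=P(u)$ is not rational over $\R$.
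\end{corollary}
\begin{pf}
The form $\langle1,1,1,-P\rangle$ is definite for some ordering of $\R(u)$, so it is anisotropic. Take $\Delta\subset\P^1$ to be the zero locus of $P$.
\end{pf}

The threefolds of \cite{CTP,BP} have $P=u\,p(u)$ with $p$ separable and non-negative. So all of them are irrational in large degree, although their real loci are connected and the intermediate Jacobian obstructions vanish.

\section{Del Pezzo Fibrations and Stable Rationality}\label{sdp}

The data used so far do not change much on multiplying by $\P^m$. We finish with one which is special to fibres of dimension two, and which can therefore separate rationality from stable rationality.

Let $K=k(S)$ be a quotient of $X$ with $\dim X=\dim S+2$. The {\it splitting field} of a smooth projective geometrically rational surface $Z$ over $K$ is the Galois extension cut out by the action on $\Pic Z_{\bar K}$.

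\begin{proposition}\label{ppic}
The following is a ramification datum. A place of $K$ is bad if it ramifies in the splitting field of every smooth projective model of $k(X)/K$. A place of a quotient $F\supsetneq K$ is bad if it is non-split. Other quotients have no bad places.
\end{proposition}
\begin{pf}
By lemma~\ref{lsplit} we need only check condition 2) for $E=K\subsetneq F$. If $F=k(X)$, then $v$ is unramified in the splitting field of the generic fibre of $\Y$, by smooth and proper base change.

Otherwise the generic fibre $Y$ of $\Y$ is a conic, and $k(X)$ is the function field of a conic over $F$, with Brauer class $\alpha$ say. Let $Z\to Y$ be a relatively minimal conic bundle model. Its singular fibres lie over the points where $\alpha$ ramifies. Their components are defined over the quadratic extensions given by the residues. By lemma~\ref{lres}, these points lie on $\D$, which is \'etale over $\O_v$, and the quadratic extensions are unramified over $v$. So the inertia groups over $v$ fix every component of every singular fibre. These components, the fibre class and $K_Z$ span $\Pic Z_{\bar K}\otimes\Q$. Hence $v$ is unramified in the splitting field of $Z$.
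\end{pf}

\begin{theorem}\label{tdp}
Let $\pi:X\dar S$ be a Fano fibration with $\dim X\le N$. Suppose its generic fibre is birational to a smooth surface $Z$ with $K_Z^2\le4$, which is either a del Pezzo surface of Picard rank one or a conic bundle of Picard rank two. If the splitting field of $Z$ ramifies along every component of an $N$-large divisor, then $\pi$ has rigid base.
\end{theorem}
\begin{pf}
We use Iskovskikh's factorization of birational maps between such surfaces into links \cite[Theorems 2.5 and 2.6]{Is}. A link starting from a Mori fibre surface with $K^2\le4$ is one of the following: a Geiser or Bertini involution, an elementary transformation in smooth fibres, a change of conic bundle structure, the blow up of a rational point on a quartic del Pezzo surface, or the inverse of this blow up. Each preserves the condition $K^2\le4$ and the splitting field.

Every smooth projective model of $k(X)/K$ has a birational morphism to a Mori fibre surface. So its splitting field contains that of $Z$. The components of the given divisor are therefore bad for the datum of proposition~\ref{ppic}, and case 2) of theorem~\ref{trigid} applies.
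\end{pf}

\begin{corollary}
Let $n\ge1$ and $e\ge(n+1)/\e_{n+2}$, and put $f=t_1^e+\dots+t_n^e$. Then the complex variety $X$ of dimension $n+2$ defined by
$$y^2-(f^2-1)z^2=x^3-3x+2f$$
is stably rational but not rational.
\end{corollary}
\begin{pf}
Let $K=\C(t_1,\dots,t_n)$ and $a=f^2-1$. The cubic $P=x^3-3x+2f$ has discriminant $-108a$, and $a$ is not a square. The cubic is irreducible over $K$. Indeed, a root would be a polynomial $g$ with $(g-1)^2(g+2)=2(1-f)$, whereas $1-f$ is squarefree and non-constant. By \cite[Th\'eor\`eme 1]{BCSS}, the surface $y^2-az^2=P(x)$ is stably rational over $K$ whenever $P$ is an irreducible cubic whose discriminant is $a$ up to squares. So $X$ is stably rational over $\C$.

The closure of this surface in $\P^3_K$ is a cubic whose only singularities are two conjugate $A_2$ points. Hence $X\dar\P^n$ is a Fano fibration. The surface is also a conic bundle over the $x$-line with class $(a,P)$. This class ramifies exactly at $P=0$ and at infinity, with residue $a$. So a relatively minimal model $Z$ has four singular geometric fibres and $K_Z^2=4$. Its splitting field contains $\sqrt a$, and therefore ramifies along the smooth hypersurface $f=1$ of degree $e$. Theorem~\ref{tdp} shows that $X$ is irrational.
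\end{pf}

The table lists the fibrations which we have shown to have rigid base. In each row the total space has dimension at most $N$ and $\Delta$ is $N$-large.

\begin{center}
\begin{tabular}{l|l|c}
generic fibre & condition along $\Delta$ & theorem\\ \hline
any rationally connected variety & non-split & \ref{trigid}\\
Brauer-Severi variety $\times\,\P^m$ & Brauer class ramifies & \ref{tbs}\\
anisotropic quadric surface $\times\,\P^m$ & centre of $Cl_0(q)$ ramifies & \ref{tquad}\\
minimal del Pezzo surface, $K^2\le4$ & splitting field ramifies & \ref{tdp}
\end{tabular}
\end{center}

\end{document}
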